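\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\crn}{\mbox{\rm cr}}
\newcommand{\lcr}{\mbox{\rm lin-cr}}
\newcommand{\E}{{\bf E}}

\title{Straight-line drawings with few crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a graph $G$ can be drawn in the plane with $k$ crossings,
and let $\sigma$ be the sum of the squares of its degrees. We prove that
$G$ has a straight-line drawing with $O(k+\sigma)$ crossings. This
removes the logarithmic factor from the best earlier bound of this form.
It follows that graphs with $n$ vertices and maximum degree $\Delta$ that
exclude a fixed minor have rectilinear crossing number $O(\Delta n)$.
\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple. In a {\em drawing} of a
graph, the vertices are distinct points of the plane and the edges are
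simple arcs. We adopt the usual conventions:
\begin{enumerate}
\item the interior of an edge contains no vertex;
\item two edges have finitely many interior points in common, and they
cross at each of them;
\item no point is interior to three edges.
\end{enumerate}
The {\em crossing number} $\crn(G)$ is the smallest number of crossings
in a drawing of $G$. If the edges have to be straight-line segments, we
obtain the {\em rectilinear crossing number} $\lcr(G)$. We write $n$, $m$,
and $\Delta$ for the number of vertices, the number of edges, and the
maximum degree of $G$, and we put
$$\sigma(G)=\sum_{v\in V(G)}d(v)^2,$$
where $d(v)$ is the degree of $v$.

By F\'ary's theorem \cite{F48}, $\crn(G)=0$ implies $\lcr(G)=0$. Bienstock
and Dean \cite{BD93} discovered that graphs of crossing number $4$ can
have arbitrarily large rectilinear crossing number. Large degrees are
responsible for this, since $\lcr(G)=O(\Delta\cdot\crn(G)^2)$
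\cite{BD92}. Shahrokhi, S\'ykora, Sz\'ekely, and Vr\v{t}o \cite{SSSV04}
proved that
$$\lcr(G)=O\big((\crn(G)+\sigma(G))\log n\big).$$
They place the vertices in convex position, and for such drawings the
logarithm is necessary, as the square grid shows. To our knowledge, this
has remained the best general bound in terms of $\crn(G)+\sigma(G)$.
Our purpose is to remove the logarithm.

\medskip

\noindent{\bf Theorem 1.} {\em There is an absolute constant $C$ such
that every graph $G$ satisfies
$$\lcr(G)\le C\big(\crn(G)+\sigma(G)\big).$$}

Wood and Telle \cite{WT07} showed that graphs of bounded degree with no
$H$ minor have crossing number $O(n)$, for every fixed graph $H$.
Dujmovi\'c, Kawarabayashi, Mohar, and Wood \cite{DKMW08} obtained the
tight bound $\crn(G)\le c_H\Delta n$ for all graphs with no $H$ minor.
It has been an open problem whether such a bound can be achieved with
straight-line edges. Linear bounds were found for graphs of bounded degree
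and bounded treewidth \cite{WT07} and for $H=K_{3,3}$ \cite{DKMW08}.
Dujmovi\'c and La Rose \cite{DL24} proved the bound $O(\Delta n)$ whenever
$\crn(H)\le 1$. These results do not even cover the graphs of bounded
degree on the torus. We have $\sigma(G)\le 2\Delta m$, and a graph with no
$H$ minor has $O(n)$ edges \cite{M67}. Hence Theorem 1 and the bound of
\cite{DKMW08} settle the problem for all $H$.

\medskip

\noindent{\bf Corollary 1.} {\em For every graph $H$ there is a constant
$c'_H$ such that $\lcr(G)\le c'_H\Delta n$ holds for all graphs $G$ with
no $H$ minor.}

\medskip

If $m\ge 4n$, then $\crn(G)\ge m^3/(64n^2)$ by the Crossing Lemma (see
\cite{AZ}), and the term $\sigma(G)\le 2\Delta m$ can be absorbed.

\medskip

\noindent{\bf Corollary 2.} {\em If $m\ge 4n$, then
$\lcr(G)\le C(1+128\Delta n^2/m^2)\,\crn(G)$. In particular,
$\lcr(G)=O(\Delta\cdot\crn(G))$ for these graphs, and
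$\lcr(G)\le 65C\cdot\crn(G)$ for all regular graphs of degree at least
$8$.}

\medskip

Our plan has a parallel in the work of Pach and T\'oth \cite{PT04} on
$x$-monotone drawings in which any two edges cross an even number of
times. Following Cairns and Nikolayevsky \cite{CN00}, they thicken the
drawing into a surface. They construct a function on this surface which
serves as the $x$-coordinate of a better monotone drawing. Then they
straighten the edges, changing only the $y$-coordinates of the vertices.
We take two similar steps. In the first one, we give the surface a metric
and obtain the coordinates from a conformal map. In the second one, we
cannot quote their stretching theorem, because it fails in the presence of
crossings: every graph has an $x$-monotone drawing with at most
$2\crn(G)^2$ crossings \cite{PT12}, while $\lcr(G)$ may be far larger. We
therefore restrict ourselves to monotone curves of a special kind.

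Place the vertices of $G$ so that no two of them lie on a common
horizontal or vertical line. Let $\ell_1,\ell_2,\ldots,\ell_s$ be a
sequence of distinct horizontal lines that avoid the vertices, such that
the endpoints of each edge are separated by at least one of them. The
{\em first} line of the sequence that separates the endpoints of an edge
is called its {\em wall}. The {\em staircase} of the edge $ab$ runs
vertically from $a$ to the wall, then along the wall, and then vertically
to $b$. These curves form a {\em staircase representation} of $G$. Two
staircases may overlap, so we count intersecting pairs rather than
crossing points. Edges with no common endpoint are called
{\em non-adjacent}.

Sections 2 and 3 contain the proofs of the following statements.

\medskip

\noindent{\bf Theorem 2.} {\em Every connected graph $G$ has a staircase
representation in which at most $C(\crn(G)+\sigma(G))$ pairs of
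non-adjacent edges intersect, where $C$ is an absolute constant.}

\medskip

\noindent{\bf Theorem 3.} {\em For every staircase representation of a
graph, there is a straight-line drawing with the same $x$-coordinates, in
which two non-adjacent edges cross only if their staircases intersect.}

\medskip

Adjacent edges never cross in a straight-line drawing. Thus, Theorem 1
follows if we apply Theorems 2 and 3 to each component of $G$ and place
the resulting drawings side by side.

By \cite{BD93}, the term $\sigma(G)$ cannot be omitted from Theorem 1. We
do not know whether it can be omitted for graphs of bounded degree.
Theorem 1 answers this question only when $\crn(G)$ is at least a constant
times $n$.

\section{Proof of Theorem 2}

We may suppose that $G$ has at least one edge. The closed disk of radius
$t$ about $z$ is denoted by $B(z,t)$. Integrals along curves are taken with
respect to arc length, and integrals with no indicated domain are taken
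over the plane, with respect to area. We write $\E$ for expectation and
$C_1,C_2,\ldots$ for absolute constants.

We start by constructing a random system of curves that represent the
edges and are well spread out on average.

\medskip

\noindent{\bf Lemma 2.1.} {\em There exist a fixed Borel function
$g\ge 0$ on the plane, a random placement of the vertices of $G$ at
distinct points, and for each edge $e$ a random rectifiable curve
$\Gamma_e$ joining its endpoints, with the following properties.

{\rm (i)} $\int g^2\le 12(\crn(G)+\sigma(G))$.

{\rm (ii)} For every Borel function $\psi\ge 0$, we have
$\sum_e\E\int_{\Gamma_e}\psi\le\int\psi g$.

{\rm (iii)} If $e$ and $f$ are non-adjacent, then $\Gamma_e$ and $\Gamma_f$
are independent.}

\medskip

\noindent{\bf Proof.} Fix a drawing of $G$ with $k=\crn(G)$ crossings. The
crossings cut the edges into $m+2k$ {\em pieces}. Take an open Euclidean
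square $Q_v$ of side length $d(v)$ for each vertex $v$, and an open unit
square for each crossing and for each piece. Orient all of them, and glue
them together as follows.

Divide the bottom side of $Q_v$ into $d(v)$ open unit intervals, and assign
them to the pieces incident to $v$, in their cyclic order around $v$.
Likewise, assign the four open sides of the square of a crossing to the
four pieces incident to it, in their cyclic order. Every piece receives two
intervals, one at each end. Attach two opposite open sides of its square to
these intervals, by isometries compatible with the orientations. The open
squares, together with the intervals of attachment, form a connected
oriented surface $S$, which is locally isometric to the plane. As all
cyclic orders have been respected, $S$ is homeomorphic to a thin open
neighborhood of the drawing. Since $m\le\sigma(G)$, the area of $S$ is
$$\sigma(G)+k+(m+2k)\le 3(k+\sigma(G)).$$

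At each crossing, the two pieces that belong to the same edge are attached
to opposite sides. Therefore, the unit squares along an edge $e=uv$ form a
straight band of width $1$, leading from $Q_u$ to $Q_v$. The segments that
run through this band parallel to its sides will be called the {\em lanes}
of $e$.

For each vertex $v$, pick a point $P_v\in Q_v$, and for each edge, pick one
of its lanes. Make all these choices uniformly and independently. For
$e=uv$, define a curve $\gamma_e$ in $S$ as follows. It starts at $P_u$ and
moves parallel to the bottom side of $Q_u$ until it is above the end of the
chosen lane. Then it descends to the lane and follows it to $Q_v$, where it
reaches $P_v$ in the symmetric way. We claim that every Borel function
$\chi\ge 0$ on $S$ satisfies
\begin{equation}\label{flat}
\sum_e\E\int_{\gamma_e}\chi\le 2\int_S\chi .
\end{equation}
This can be checked square by square. A unit square belongs to at most two
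bands, and each of them contributes exactly the integral of $\chi$ over the
square. Consider now $Q_v$. The vertical part of each of the $d(v)$ curves
lies on a vertical line that is uniformly distributed in its own column of
width $1$. Together, these parts contribute at most $\int_{Q_v}\chi$. The
horizontal parts lie on the horizontal line through $P_v$, whose height is
uniformly distributed in an interval of length $d(v)$. Each of them
contributes at most $\frac{1}{d(v)}\int_{Q_v}\chi$. This proves
(\ref{flat}).

The orientation-preserving local isometries make $S$ a Riemann surface.
According to Koebe's uniformization theorem, every Riemann surface
homeomorphic to a connected open subset of the plane has an injective
holomorphic map into the complex plane \cite[Chapter III]{AS60}. Let
$\varphi$ be such a map for $S$. At each point, it multiplies lengths by a
positive factor $\lambda=|\varphi'|$ and areas by $\lambda^2$. Place each
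vertex $v$ at $\varphi(P_v)$, and let $\Gamma_e=\varphi(\gamma_e)$. Put
$g(\varphi(P))=2/\lambda(P)$ for $P\in S$, and $g=0$ outside $\varphi(S)$.

Then $\int g^2$ is four times the area of $S$, which gives (i). Applying
(\ref{flat}) to $\chi=(\psi\circ\varphi)\lambda$, we get
$$\sum_e\E\int_{\Gamma_e}\psi\le 2\int_S(\psi\circ\varphi)\lambda
=\int\psi g,$$
which is (ii). Finally, $\Gamma_{uv}$ depends only on $P_u$, $P_v$, and the
lane chosen for $uv$, so (iii) holds. $\Box$

\medskip

Any placement of the vertices at distinct points can be turned into a
{\em random staircase representation}. First, rotate the coordinate axes
through a uniformly distributed angle. Next, choose horizontal lines
$\ell_1,\ell_2,\ldots$ independently and uniformly between the lowest and
the highest vertex, until the endpoints of every edge are separated. With
probability $1$, the process stops and yields a staircase representation.

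For two distinct points $a$ and $b$ at distance $\delta$, let $K(z)=1/|z|$
if $|z|\le 4\delta$, with $K(0)=\infty$, and let $K(z)=0$ otherwise. Define
$$L(z)=\int_0^1K\big(z-a-\tau(b-a)\big)\,d\tau,\qquad
W_{ab}(z)=K(z-a)+K(z-b)+L(z).$$

\medskip

\noindent{\bf Lemma 2.2.} {\em Fix the positions of the vertices. Let $ab$
and $cd$ be non-adjacent edges with $|c-d|\le|a-b|$, and let $\Gamma$ be any
rectifiable curve from $c$ to $d$. Then the random staircases of $ab$ and
$cd$ intersect with probability at most $2\int_\Gamma W_{ab}$.}

\medskip

\noindent{\bf Proof.} Put $\delta=|a-b|$ and $\rho=|c-d|$. The two
staircases are contained in $B(a,\delta)$ and in $B(c,\rho)$, respectively.
Hence we may assume that $|a-c|\le 2\delta$.

Let $w$ be a point of the segment $ab$, and put $r=|w-c|$. Every point of
$B(c,\rho)$ is within distance $r+\rho\le 4\delta$ of $w$, and the part of
$\Gamma$ in this disk has length at least $\rho$. Thus,
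$$\int_\Gamma K(z-w)\ge\frac{\rho}{r+\rho}.$$
If $r>\rho$, a line through $w$ with uniformly distributed direction meets
$B(c,\rho)$ with probability $\frac2\pi\arcsin\frac\rho r\le\frac\rho r$.
So, for every value of $r$, this probability is at most
\begin{equation}\label{line}
\frac{2\rho}{r+\rho}\le 2\int_\Gamma K(z-w).
\end{equation}

The staircase of $ab$ is covered by the vertical lines through $a$ and $b$
and by the wall of $ab$. Each of the first two lines has a uniformly
distributed direction. Once the axes are given, the wall is uniformly
distributed among the horizontal lines that separate $a$ from $b$.
Consequently, it meets the segment $ab$ at a uniformly distributed point,
which is independent of the direction of the axes. If the two staircases
intersect, then one of our three lines meets $B(c,\rho)$. The lemma follows
by adding up the bounds (\ref{line}) for $w=a$, for $w=b$, and for a
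uniformly distributed point $w$ of the segment. $\Box$

\medskip

To estimate the total contribution of the shorter edges, we introduce the
function
$$h(z)=\sup_{t>0}\Big(\frac{1}{\pi t^2}\int_{B(z,t)}g^{3/2}\Big)^{2/3},$$
where $g$ is given by Lemma 2.1. It is lower semicontinuous, and $h^{3/2}$
is the Hardy--Littlewood maximal function of $g^{3/2}$. The maximal
operator is bounded on $L^p$ for every $p>1$ \cite[Chapter I]{S70}. Taking
$p=4/3$, we obtain
\begin{equation}\label{max}
\int h^2\le C_1\int g^2 .
\end{equation}

\medskip

\noindent{\bf Lemma 2.3.} {\em For any two distinct points $a,b$ and any
rectifiable curve $\Gamma$ joining them, we have
$\int W_{ab}\,g\le C_2\int_\Gamma h$.}

\medskip

\noindent{\bf Proof.} Let $\delta=|a-b|$. We deal with the three terms of
$W_{ab}$ separately.

Put $A(t)=\int_{B(a,t)}g$. If $|z-a|=t>0$, then $B(a,8t)\subset B(z,9t)$,
so H\"older's inequality gives $A(8t)\le 81\pi t^2h(z)$. Along $\Gamma$,
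the distance from $a$ takes every value in $(0,\delta)$, and it changes no
faster than the arc length. Therefore,
$$81\pi\int_\Gamma h\ \ge\ \int_0^\delta\frac{A(8t)}{t^2}\,dt
\ =\ \int_{B(a,8\delta)}\Big(\frac{8}{|z-a|}-\frac1\delta\Big)g(z)
\ \ge\ 4\int K(z-a)g(z).$$
In the last step we used that the integrand is non-negative, and that
$1/\delta\le 4/|z-a|$ on $B(a,4\delta)$. This takes care of the first term,
and the second one is symmetric.

For the third term, choose coordinates in which $a=(0,0)$ and
$b=(\delta,0)$. The function $L$ vanishes outside $B(a,5\delta)$. The
distance between $(x,y)$ and $(\xi,0)$ is at least
$|x-\xi|^{3/4}|y|^{1/4}$, whence
$$L(x,y)\le\frac{1}{\delta|y|^{1/4}}\int_0^\delta
\frac{d\xi}{|x-\xi|^{3/4}}\le\frac{8}{\delta^{3/4}|y|^{1/4}}.$$
Integrating the cube of this bound over the square
$|x|,|y|\le 5\delta$, we find that $\int L^3\le C_3/\delta$. For every
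$z\in B(a,\delta)$ we have $B(a,5\delta)\subset B(z,6\delta)$. So, by
H\"older's inequality,
$$\int Lg\le\Big(\frac{C_3}{\delta}\Big)^{1/3}
\Big(\int_{B(a,5\delta)}g^{3/2}\Big)^{2/3}
\le\Big(\frac{C_3}{\delta}\Big)^{1/3}(36\pi\delta^2)^{2/3}h(z)
=C_4\,\delta\,h(z).$$
The part of $\Gamma$ in $B(a,\delta)$ has length at least $\delta$. It
follows that $\int Lg\le C_4\int_\Gamma h$. $\Box$

\medskip

We can now finish the proof of Theorem 2. Choose the vertices and the
curves $\Gamma_e$ according to Lemma 2.1, and then construct a random
staircase representation on these vertices. Let $X$ be the number of pairs
of non-adjacent edges whose staircases intersect. For an edge $e=ab$, write
$W_e=W_{ab}$. Apply Lemma 2.2 to each pair of non-adjacent edges, with the
longer edge in the role of $ab$. All terms being non-negative, we may then
sum over both orders of each pair:
$$\E X\le 2\sum_e\ \sum_{f}\E\int_{\Gamma_f}W_e,$$
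where the inner sum is over the edges $f$ non-adjacent to $e$.

The function $W_e$ is determined by the endpoints of $\Gamma_e$. By Lemma
2.1(iii), conditioning on $\Gamma_e$ does not change the distribution of any
curve $\Gamma_f$ in the inner sum. Thus, Lemma 2.1(ii) can be used with
$\psi=W_e$. Together with Lemma 2.3, this gives
$$\E X\le 2\sum_e\E\int W_e\,g\le 2C_2\sum_e\E\int_{\Gamma_e}h .$$
Use Lemma 2.1(ii) once more, now with $\psi=h$. By the Cauchy--Schwarz
inequality, (\ref{max}), and Lemma 2.1(i), we conclude that
$$\E X\le 2C_2\int hg\le 2C_2\sqrt{C_1}\int g^2
\le 24\,C_2\sqrt{C_1}\,\big(\crn(G)+\sigma(G)\big).$$
For some outcome, $X$ does not exceed its expectation. $\Box$

\medskip

\noindent{\bf Remark.} The squares $Q_v$ are a continuous version of the
$d(v)\times d(v)$ grids with which Pach, Shahrokhi, and Szegedy
\cite{PSS96} bounded the bisection width in terms of $\crn(G)+\sigma(G)$.
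Cutting a conformal picture of a planar graph at random is familiar from
the circle packing proof of the separator theorem \cite{MTTV97}, and random
hierarchies of lines were used by Arora \cite{A98}. A drawing by recursive
bisection, as in \cite{SSSV04}, may spend the amount $\crn(G)+\sigma(G)$ on
each of its $\log n$ levels. In Lemma 2.3, the crossings at distance about
$t$ from an endpoint are charged to the part of the curve at distance about
$t$ from it, so different scales are paid for by different parts of the
curve.

\section{Proof of Theorem 3}

Consider a staircase representation with lines $\ell_1,\ldots,\ell_s$, and
let $x(p)$ stand for the $x$-coordinate of a point $p$. Let $\eta$ and $D$
be the smallest and the largest difference between the $x$-coordinates of
two distinct vertices. Fix $0<\varepsilon<\eta/(4D)$, and note that
$\varepsilon<1/4$. For each vertex $p$, define
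$$Y(p)=\sum_{i\,:\ p\ {\rm is\ above}\ \ell_i}\varepsilon^i,
\qquad p'=(x(p),Y(p)).$$
The words ``above'' and ``below'' will always refer to the original
positions of the vertices. If $p$ is below $r$, then $Y(r)-Y(p)$ is the sum
of the numbers $\varepsilon^i$ over all lines $\ell_i$ that separate $p$
from $r$. In particular, $Y(p)\le Y(r)$.

\medskip

\noindent{\bf Lemma 3.1.} {\em Let $ab$ be an edge with wall $\ell_i$, where
$a$ is below $b$. Then

{\rm (i)} $Y(b)-Y(a)\ge\varepsilon^i$;

{\rm (ii)} $Y(p)-Y(a)\le 2\varepsilon^{i+1}$ for every vertex $p$ below
$\ell_i$;

{\rm (iii)} $Y(b)-Y(p)\le 2\varepsilon^{i+1}$ for every vertex $p$ above
$\ell_i$.}

\medskip

\noindent{\bf Proof.} Part (i) holds because $\ell_i$ separates $a$ from
$b$. In (ii), we may assume that $p$ is above $a$. Then every line $\ell_j$
separating $a$ from $p$ also separates $a$ from $b$, and is different from
$\ell_i$. By the definition of the wall, $j>i$. Hence
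$Y(p)-Y(a)\le\sum_{j>i}\varepsilon^j\le 2\varepsilon^{i+1}$. Part (iii) is
symmetric. $\Box$

\medskip

Let $ab$ and $cd$ be non-adjacent edges, with $a$ below $b$ and $c$ below
$d$. Suppose that the closed segments $a'b'$ and $c'd'$ have a common point
$q=(x_0,y_0)$. We show that the staircases of the two edges intersect. Let
$\ell_i$ and $\ell_j$ be the walls of $ab$ and $cd$, respectively. We may
assume that $i\le j$.

\medskip

\noindent{\sc Case 1.} $i=j$.

The number $x_0$ lies between $x(a)$ and $x(b)$, and also between $x(c)$
and $x(d)$. The point of $\ell_i$ with this $x$-coordinate belongs to both
staircases.

\medskip

\noindent{\sc Case 2.} $i<j$.

Now $\ell_i$ does not separate $c$ from $d$. Reflecting the representation
in a horizontal line only replaces $Y$ by a constant minus $Y$, so we may
assume that $c$ and $d$ are both below $\ell_i$. Then $\ell_j$ is below
$\ell_i$ as well. By Lemma 3.1(i) and (ii),
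$$y_0-Y(a)\le Y(d)-Y(a)\le 2\varepsilon^{i+1}
\le 2\varepsilon\big(Y(b)-Y(a)\big).$$
Since $q$ lies on the segment $a'b'$, this implies
$$|x_0-x(a)|\le 2\varepsilon D<\eta/2.$$
On the other hand, $x_0$ lies between $x(c)$ and $x(d)$, and each of these
two numbers differs from $x(a)$ by at least $\eta$. Therefore, $x(a)$ also
lies between $x(c)$ and $x(d)$, and we have $|x_0-x(d)|>\eta/2$. Using that
$q$ lies on the segment $c'd'$, we obtain
$$Y(d)-Y(a)\ge Y(d)-y_0>\frac{\eta}{2D}\big(Y(d)-Y(c)\big)
>2\varepsilon^{j+1}.$$
By Lemma 3.1(iii), applied to the edge $cd$, the vertex $a$ cannot be above
$\ell_j$. Thus, the vertical part of the staircase of $ab$ that leads from
$a$ up to $\ell_i$ meets $\ell_j$. It does so at a point whose
$x$-coordinate is between $x(c)$ and $x(d)$, that is, at a point of the
staircase of $cd$.

\medskip

We have shown that non-adjacent edges with disjoint staircases become
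disjoint closed segments. They remain disjoint under any sufficiently small
change of the numbers $Y(p)$. As the $x$-coordinates of the vertices are
distinct, a generic small change also ensures that no three vertices are
collinear and that no point is interior to three edges. This yields the
required straight-line drawing. $\Box$

\medskip

\noindent{\bf Remark.} The observation that segments behave like
staircases when one coordinate is stretched at rapidly changing rates
underlies the stair-convexity of Bukh, Matou\v{s}ek, and Nivasch
\cite{BMN11}. In their setting the rates increase along the axis. Here they
are ordered by the sequence $\ell_1,\ldots,\ell_s$, which is what allowed us
to choose the walls at random.

\end{document}
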